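# Rigidity of finite-sided Dirichlet domains in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a Zariski-dense discrete subgroup of a simple Lie group of higher rank. We prove that if nearest points in an orbit of Γ are coarsely unique for some invariant Finsler metric, then Γ is a uniform lattice or an Anosov subgroup. This classifies the Zariski-dense groups with a properly finite-sided Dirichlet domain. For Selberg's domains we also allow cusps. We determine which lattices in SL(n,ℝ), and which strongly irreducible discrete subgroups of SL(3,ℝ), have a finite-sided domain. In particular, no thin subgroup of SL(3,ℤ) has one.

## 1. Introduction

### Setting

Let G be a connected simple linear Lie group of real rank r ≥ 2. Let X = G/K be its symmetric space with base point o, let μ: G → 𝔞⁺ be the Cartan projection, and let W be the Weyl group. A W-invariant norm on 𝔞, possibly asymmetric, defines an invariant Finsler metric

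$$d(go,ho)=\|\mu(g^{-1}h)\|.$$

For a nonzero linear form ω, the norm max_w ω(wv) gives the polyhedral metric d_ω.

For G = SL(n,ℝ), X is the space of positive definite matrices of determinant one, with g·Y = gYgᵀ. Selberg's invariant log tr(Y₁⁻¹Y₂) has linear bisectors. It is within log n of 2d_{ω₁}, where ω₁ is the first coordinate.

Let δ denote either a metric d or Selberg's invariant. Compactify X by taking the closure X̄ of the functions β_x = δ(·,x) − δ(o,x). The Dirichlet domain of a discrete group Γ is

$$\{\beta\in\bar X:\ \beta(\gamma o)\ge0\ \text{ for all }\gamma\in\Gamma\}.$$

For Selberg's invariant we call it a *Selberg domain*. It is *finite-sided* if finitely many of these inequalities define it in X. It is *properly finite-sided* [DR] if all but finitely many of them hold on a fixed neighbourhood of it in X̄. In rank one, the latter property characterizes convex cocompact groups.

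A finitely generated group Γ is *ω-undistorted* if |ω(wμ(γ))| ≥ A|γ| − A′ for all γ ∈ Γ and w ∈ W, with A > 0.

### Previous results

Selberg domains are finite-sided for uniform lattices [Se] and for SL(n,ℤ) [Ve]; see also [Lo]. Kapovich [Ka] based a Poincaré algorithm on these domains, and it can halt only if the domain is finite-sided. He asked whether this holds for non-uniform lattices and for Anosov subgroups. The lattice question is recorded as open in [Du2].

Du [Du1] studied abelian subgroups of SL(3,ℝ) and constructed Schottky domains for even n. He excluded non-degenerate Schottky domains for odd n, crediting the case n = 3 to Bobb and Riestenberg.

The strongest general result is due to Davalo and Riestenberg [DR]. If Γ is ω-undistorted, all its d_ω-Dirichlet domains are properly finite-sided. When ω = ω₁, so are all its Selberg domains. They note that the converse fails for uniform lattices. They also show that lattices in SO(n,1) have infinite-sided Selberg domains at certain base points, and they ask whether a non-elementary convex cocompact subgroup of SO(2,1) can have a finite-sided one.

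### New results

Put N_c(x) = {γ ∈ Γ : d(γo,x) ≤ d(Γo,x) + c}. Say that Γo has *coarsely unique nearest points* if, for some c > 0, the sets N_c(x)o have diameter bounded independently of x ∈ X.

**Theorem A.** Let Γ < G be discrete and Zariski dense. Suppose Γo has coarsely unique nearest points for some invariant Finsler metric. Then Γ is a uniform lattice or an Anosov subgroup. In the second case, Γ is ω-undistorted for every ω that is the derivative of the norm at some point.

Kleiner–Leeb [KL] and Quint [Q] proved that Riemannian convex cocompactness forces such a group to be a uniform lattice. Theorem A is a counterpart for a condition that Anosov groups can also satisfy. It assumes neither hyperbolicity nor regularity.

**Corollary B.** For Γ < G discrete and Zariski dense, the following are equivalent:

1. Some d_ω-Dirichlet domain is properly finite-sided.
2. Every d_ω-Dirichlet domain is properly finite-sided.
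3. Γ is a uniform lattice or is ω-undistorted.

The same holds for Selberg domains with ω = ω₁, and for odd n only uniform lattices occur. For Selberg domains, "properly" may be omitted if no element of infinite order has an eigenvalue of modulus one.

The next results allow cusps. Let n ≥ 3.

**Theorem C.** Let Γ < SL(n,ℝ) be discrete and Zariski dense. Suppose some element has exactly one eigenvalue of modulus ≥ 1, counted with multiplicity. If some Selberg domain of Γ is finite-sided, then Γ is a lattice.

A lattice is of *inner type* if it is commensurable with 𝒪 ∩ SL(n,ℝ), for a unital subring 𝒪 that is a lattice in the vector space M_n(ℝ).

**Theorem D.** If a lattice in SL(n,ℝ) is uniform or of inner type, all its Selberg domains are finite-sided. Otherwise none is.

**Corollary E.** A strongly irreducible discrete subgroup of SL(3,ℝ) has a finite-sided Selberg domain if and only if it is a uniform lattice or is commensurable with a conjugate of SL(3,ℤ).

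These results answer Kapovich's lattice question and the SO(2,1) question of [DR]. They show that Poincaré's algorithm never halts on a Zariski-dense subgroup of infinite index in SL(3,ℤ). This includes the surface groups proposed as applications in [Du1]. In §7 we also prove Kapovich's completeness conjecture.

For n ≥ 4, we do not classify the Zariski-dense non-lattices that fail the eigenvalue hypothesis of Theorem C and have a finite-sided, but not properly finite-sided, domain.

## 2. Centralizers and the limit set

In §§2–3, Γ is discrete and Zariski dense. Let P = MAN be a minimal parabolic subgroup and Π the set of simple roots. For J ⊂ Π let w_J be the longest element of W_J, and put w₀ = w_Π.

A loxodromic element has the form γ = g m eᵃ g⁻¹, with m ∈ M and a in the interior of 𝔞⁺. Its Jordan projection is a. Its attracting and repelling flags are γ⁺ = gP and γ⁻ = gw₀P.

We use two facts due to Benoist [Be, §§1.2–1.3, 3.6, 4].

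**(B1)** There is a unique minimal closed Γ-invariant set Λ ⊂ G/P. It contains γ^± for all loxodromic γ ∈ Γ. Its nonempty open subsets are Zariski dense.

**(B2)** The asymptotic cone ℒ of μ(Γ) is convex, has nonempty interior, and is invariant under the opposition involution. For any nonempty open O ⊂ Λ×Λ, the rays through the Jordan projections of loxodromic γ ∈ Γ with (γ⁺,γ⁻) ∈ O are dense in ℒ.

Consequently, every nonempty invariant open O ⊂ Λ×Λ is dense. Indeed, choose (γ⁺,γ⁻) ∈ O. Applying powers of γ shows that O contains (ξ,γ⁻) for every ξ ∈ Λ opposite to γ⁻. So its closure contains Λ×{γ⁻}, and minimality gives the claim.

The centralizer Z in Γ of a loxodromic γ = g m eᵃ g⁻¹ lies in gMAg⁻¹. The logarithms of the A-components of its elements form a lattice B_ℤ in a subspace B ⊂ 𝔞 containing a.

**Theorem 2.1.** If Λ ≠ G/P, there is a dense open O ⊂ Λ×Λ such that B = ℝa for every loxodromic γ ∈ Γ with (γ⁺,γ⁻) ∈ O.

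Define

$$\Omega=\{g\in G: gP,\ gw_0P\in\Lambda\},\qquad \Sigma=\{w\in W:\Omega w\subset\Omega\}.$$

Then Ω/MA is the set of opposite pairs in Λ×Λ, which is open and dense by (B1). Since W is finite, Σ is a subgroup. The following holonomy argument is modelled on [KL] and [Q].

**Lemma 2.2.** If w_J ∈ Σ and J ≠ Π, then the preimage of Λ in G is right invariant under the standard parabolic subgroup P_J.

*Proof.* Let P_J = LU be the Levi decomposition, LŪ the opposite parabolic, and Q = L ∩ P. Define closed subsets of L/Q by

$$\Lambda^+(g)=\{\ell Q:g\ell P\in\Lambda\},\qquad \Lambda^-(g)=\{\ell Q:g\ell w_Jw_0P\in\Lambda\}.$$

For u ∈ U, ū ∈ Ū and ℓ ∈ L we have

$$\Lambda^+(gu)=\Lambda^+(g),\qquad \Lambda^-(g\bar u)=\Lambda^-(g),\qquad \Lambda^\pm(g\ell)=\ell^{-1}\Lambda^\pm(g).$$

*We claim that Λ⁺(g) = Λ⁻(g) whenever both are nonempty.* Take ζ ∈ Λ⁺(g) and ζ′ ∈ Λ⁻(g). If they are opposite, write (ζ,ζ′) = (ℓQ, ℓw_JQ). Then gℓ ∈ Ω, so gℓw_J ∈ Ω. This says that ζ′ ∈ Λ⁺(g) and ζ ∈ Λ⁻(g).

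The general case follows by approximation. The map (g,ℓQ,ℓ′Q) ↦ (gℓP, gℓ′w_Jw₀P) is open, and its value is an opposite pair exactly when ℓQ and ℓ′Q are opposite. Opposite pairs are dense in the closed set Λ×Λ. This proves the claim.

Fix g ∈ Ω and put F = Λ⁺(g) = Λ⁻(g). Let H be the stabilizer of F in L, a closed subgroup. By (B1), the set

$$\mathcal U=\{(u,\bar u):\Lambda^-(gu)\ne\emptyset,\ \Lambda^+(g\bar u)\neq\emptyset\}$$

meets every neighbourhood of (1,1) in a Zariski-dense subset of U×Ū.

The decomposition u⁻¹ū = ū′ℓu′⁻¹ in the big cell ŪLU defines a rational map ℓ(u,ū), with ℓ(u,1) = ℓ(1,ū) = 1. For (u,ū) ∈ 𝒰 near (1,1), put g′ = gūu′ = guū′ℓ. The claim gives

$$\Lambda^+(g')=\Lambda^+(g\bar u)=F,\qquad \Lambda^-(g')=\ell^{-1}\Lambda^-(gu)=\ell^{-1}F.$$

Applying it once more gives ℓ(u,ū) ∈ H.

Hence the Zariski closure of H contains the algebraic group H′ generated by all values of ℓ. Taking the mixed second derivative of ℓ(e^{sY},e^{tȲ}) shows that Lie(H′) contains the 𝔩-components of [𝔲,𝔲̄]. These components span 𝔩, because together with 𝔲 and 𝔲̄ they span a nonzero ideal of the simple algebra 𝔤. Thus Lie(H′) = 𝔩, and Lie(H) is an ideal of 𝔩.

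Suppose Lie(H) omits a simple factor 𝔰 of 𝔩. Then the identity component of H centralizes 𝔰. So ℓ(u,ū) centralizes 𝔰 for (u,ū) ∈ 𝒰 near (1,1), and therefore for all (u,ū). This contradicts Lie(H′) = 𝔩.

Thus H contains the connected semisimple part of L, which is transitive on L/Q. So F = L/Q. Every point of Λ is gP for some g ∈ Ω, and the lemma follows. ∎

*Proof of Theorem 2.1.* For w ∉ Σ, the set {g ∈ Ω : gw ∉ Ω} is nonempty, open and Γ-invariant, hence dense in Ω. Let O be the image in Λ×Λ of the set of g ∈ Ω lying in all of these sets.

Suppose (γ⁺,γ⁻) ∈ O and dim B ≥ 2. If B meets the interior of a chamber w𝔞⁺, so does B_ℤ. The corresponding element of Z is loxodromic, so gw ∈ Ω. By the choice of O, we get w ∈ Σ.

Follow a half-circle from a to −a in a plane contained in B. At a singular point b of this path, exactly the roots vanishing at b change sign. So consecutive chambers are w𝔞⁺ and ww_J𝔞⁺, where J ≠ Π because b ≠ 0. All these w_J lie in Σ.

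Their product is w₀, so the sets J cover Π and the groups P_J generate G. Lemma 2.2 gives Λ = G/P, a contradiction. ∎

## 3. Proof of Theorem A

Choose c > 0 and a finite symmetric F ⊂ Γ containing γ⁻¹γ′ whenever γ and γ′ lie in a common N_c(x).

The functions in X̄ are uniformly Lipschitz, and G acts continuously by (gβ)(y) = β(g⁻¹y) − β(g⁻¹o). Call β *stable* if it is bounded below on Γo, and *unstable* otherwise. Put

$$e_x(\gamma)=d(\gamma o,x)-d(\Gamma o,x).$$

**Lemma 3.1.** The unstable set is closed. The set F generates Γ, and for all x, γ, γ′,

$$c\,|\gamma^{-1}\gamma'|_F\le e_x(\gamma)+e_x(\gamma')+2c. \tag{1}$$

*Proof.* We first show that

$$\inf_{\Gamma o}\beta<\beta(\gamma o)-c\ \Longrightarrow\ \beta(\gamma fo)\le\beta(\gamma o)-c\ \text{ for some } f\in F. \tag{2}$$

By equivariance and approximation, we may take γ = 1 and β = β_x. The geodesic from o to x contains a point y with e_y(1) = c. Let fo be a nearest orbit point to y. Then f ∈ F, and

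$$d(fo,x)\le d(fo,y)+d(y,x)=d(o,x)-c.$$

This proves (2).

By (2), any γ reaches N_c(x) in at most e_x(γ)/c steps from F. This gives generation and (1).

If β is stable, choose γ with β(γo) < inf_{Γo} β + c/2. The conclusion of (2) fails for every β′ near β, so these β′ are stable. ∎

Taking x = o in (1) shows that Γ is undistorted.

Now fix a loxodromic γ = g m eᵃ g⁻¹ ∈ Γ, with Z and B as in §2. Put ρ(v) = min_{b∈B} ‖v − b‖.

**Lemma 3.2.** The difference d(Γo, geᵛo) − ρ(v) is bounded on 𝔞. Moreover, there is ε > 0, independent of γ, such that

$$\varepsilon\|b-b'\|\le \|v-b\|+\|v-b'\|-2\rho(v)\qquad(v\in\mathfrak a,\ b,b'\in B). \tag{3}$$

*Proof.* Let x = geᵛo, and let ho be a nearest orbit point. Since d(γx,x) = ‖−a‖, we have e_x(γh) ≤ ‖−a‖. By (1), h⁻¹γh lies in a finite set independent of v. As in the classical argument for centralizers in uniform lattices, h therefore lies in one of finitely many cosets Zh_i. The orbit Zo is at finite Hausdorff distance from ge^Bo, so the first assertion follows.

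Put ε = c / max_{f∈F} d(o,fo). Applying (1) to elements of Z gives (3) up to an additive constant depending on γ. Replacing (v,b,b′) by (tv,tb,tb′) and letting t → ∞ removes the constant. ∎

So each v has a unique nearest point π(v) ∈ B. The map π is continuous, and π(v+b) = π(v) + b for b ∈ B.

### Case 1: Λ ≠ G/P

Take γ with (γ⁺,γ⁻) in the set O of Theorem 2.1, so that B = ℝa. Let ω be the derivative of the norm at a point v.

The function ψ(s) = ‖v − sa‖ is convex, with ψ′(0) = −ω(a). If s₀ is its minimum point, (3) gives

$$\psi(s)\ge\psi(s_0)+\varepsilon\|a\|\,|s-s_0|.$$

Hence |ψ′| ≥ ε‖a‖ wherever ψ is differentiable. In particular, |ω(a)| ≥ ε‖a‖.

By (B2), this inequality holds throughout ℒ. It also holds for every ω∘w, since these are derivatives of the norm too. As Γ is undistorted, it is ω-undistorted.

This implies that Γ is Anosov [DR], by the following argument. Each ω∘w has constant sign on ℒ∖{0}. If ℒ∖{0} meets the wall of a simple root α, then ω∘w and ω∘ws_α have the same sign. The forms ω∘w sum to zero, so they cannot all have the same sign, and some wall is missed. Undistorted groups whose limit cone misses a wall are Anosov [KLP].

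### Case 2: Λ = G/P

Fix any loxodromic γ ∈ Γ. We will show that B = 𝔞.

**Lemma 3.3.** Let β ∈ X̄. If limsup_{t→∞} β(e^{tb}o)/t < 0 for some b ∈ B, then every point of Gβ is unstable.

*Proof.* Since β is Lipschitz, we may perturb and rescale b so that it is regular and belongs to B_ℤ. Let z ∈ Z correspond to b.

The elements p for which e^{−tb}pe^{tb} stays bounded as t → ∞ form a minimal parabolic subgroup P_b. For p ∈ P_b,

$$(gp\beta)(z^jo)=\beta(e^{jb}o)+O(1)\longrightarrow-\infty.$$

So the set of cosets hP_b for which hP_bβ consists of unstable points is nonempty. It is Γ-invariant, and it is closed by Lemma 3.1. Since Γ acts minimally on G/P_b, it is everything. ∎

Let T = π⁻¹(0) = {v : ρ(v) = ‖v‖}. For v ∈ 𝔞, let β_v be the decreasing limit of the functions β_{e^{tv}o} as t → ∞.

If v ∈ T, then gβ_v is stable by Lemma 3.2. If v ∉ T, choose b ∈ B with ‖v − b‖ < ‖v‖. Then

$$\beta_v(e^{tb}o)\le t(\|v-b\|-\|v\|),$$

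so all of Gβ_v is unstable.

Thus T is the set of v for which Gβ_v contains a stable point. In particular, **T is W-invariant**.

The map v ↦ (v + B, π(v)) is a homeomorphism from 𝔞∖T to (𝔞/B) × (B∖{0}). So 𝔞∖T is homotopy equivalent to a sphere of dimension dim B − 1. The next lemma then gives dim B = r.

**Lemma 3.4.** Let U ⊂ 𝔞∖{0} be open and W-invariant, with total rational Betti number 2. Then H_{r−1}(U;ℚ) ≠ 0.

*Proof.* Put U⁺ = U ∩ 𝔞⁺. For J ⊂ Π, let U^J and U_J be the union and the intersection of the sets U⁺ ∩ ker α, α ∈ J. Davis's formula [Da, Theorem 8.1.2] states that

$$H_*(U)\cong\bigoplus_{w\in W}H_*(U^+,U^{\mathrm{In}(w)}),$$

where In(w) is the right descent set of w.

The identity contributes rank at least one. Each proper nonempty J is the descent set of both w_J and w₀w_{Π∖J}, which are distinct because W is irreducible. Therefore H_*(U⁺,U^J) = 0 for these J.

Now use the Mayer–Vietoris spectral sequence

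$$E^1_{pq}=\bigoplus_{I\subset J,\ |I|=p+1}H_q(U^+,U_I)\ \Longrightarrow\ H_{p+q}(U^+,U^J).$$

By induction on |J|, it gives H_*(U⁺,U_J) = 0 for all proper nonempty J. Since U_Π is empty, it then gives H_{r−1}(U⁺,U^Π) ≅ H₀(U⁺) ≠ 0. This is the contribution of w₀. ∎

So B = 𝔞. If Γ were not cocompact, there would be points x_j = k_j e^{v_j}o with d(Γo,x_j) = d(o,x_j) → ∞. Pass to a subsequence such that

$$k_j\to k,\qquad v_j/\|v_j\|\to b,\qquad \beta_{e^{v_j}o}\to\beta.$$

Then kβ ≥ 0 on Γo, whereas β(e^{tb}o) = −t. This contradicts Lemma 3.3, and proves Theorem A. ∎

### Proof of Corollary B

Suppose the Dirichlet domain for δ is properly finite-sided, and define N_c(x) using δ. Choose an open neighbourhood 𝒩 of the domain and a finite set F₀ ∋ 1 such that β(γo) ≥ 0 for β ∈ 𝒩 and γ ∉ F₀.

By compactness of X̄∖𝒩, we can enlarge F₀ and find η > 0 with the following property. For each x, either F₀ meets N₀(x), or β_x(fo) ≤ −η for some f ∈ F₀. By equivariance, every element of N_c(x) is within c/η + 1 steps of N₀(x).

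Suppose next that 1, γ ∈ N₀(x) and γo ≠ o. Move x to γo along a geodesic, or along a projective segment in Selberg's case. The point γo remains nearest throughout. Just after its last visit to the domain, the moving point y lies in 𝒩 and has β_y(γo) < 0. Hence γ ∈ F₀.

So for every c, the sets N_c(x)o have uniformly bounded diameter. This property survives bounded changes of δ. Theorem A therefore gives 1 ⇒ 3 in both settings.

The implication 3 ⇒ 2 is immediate for uniform lattices, and is the theorem of [DR] otherwise. The implication 2 ⇒ 1 is trivial.

For odd n, the cone ℒ contains a nonzero vector fixed by opposition. Its middle coordinate is zero, so Γ is not ω₁-undistorted. The last assertion of the corollary follows from Lemma 4.3 below. ∎

## 4. Finite-sided Selberg domains

Conjugate Γ so that the base point is I. Let C be the cone of positive definite matrices, and put

$$\varphi_Y(\gamma)=\operatorname{tr}(\gamma Y\gamma^T),\qquad D=\{Y\in\bar C:\varphi_Y(\gamma)\ge\varphi_Y(1)\ \text{for all }\gamma\in\Gamma\}.$$

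Then γ minimizes φ_Y exactly when γ·Y ∈ D.

Assume the domain is finite-sided. Then D = 𝒫 ∩ C̄, where 𝒫 is the polyhedral cone of symmetric matrices defined by the inequalities for a finite symmetric set S ⊃ Γ ∩ SO(n). The matrix I lies in the interior of 𝒫. We make Γ a graph by joining γ to sγ for s ∈ S.

**Lemma 4.1.** For Y ∈ C̄, every set {γ : φ_Y(γ) < t} is connected. In particular, S generates Γ.

*Proof.* Take two elements of the set. Add a small generic positive definite matrix to Y, keeping both values below t. The new function is proper, dominates the old one, and has a single coset of Γ ∩ SO(n) as its set of minimizers.

Every other element has a neighbour with a smaller value. So both elements descend to this coset, which is connected. ∎

**Lemma 4.2.** Γ is a lattice if and only if 𝒫 ⊂ C̄.

*Proof.* On an affine slice of C, the invariant volume has density det(Y)^{−(n+1)/2}. If 𝒫 ⊄ C̄, the interior of 𝒫 meets ∂C. It then contains a point of C̄ where det vanishes to first order, so the volume is infinite.

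If 𝒫 ⊂ C̄, triangulate it. Let Y₁,…,Y_N generate one simplicial cone, where N = n(n+1)/2. After permuting the generators, it suffices to integrate over the matrices Σt_jY_j with 1 = t₁ ≥ … ≥ t_N.

Put r_j = rank(Y₁+…+Y_j) and u_j = t_{j+1}/t_j. Since NΣt_jY_j ≥ Σt_j(Y₁+…+Y_j), the determinant is at least a constant times ∏u_j^{n−r_j}. The integral is therefore bounded by a multiple of

$$\prod_{j<N}\int_0^1u_j^{(n+1)r_j/2-j}\,\frac{du_j}{u_j}.$$

Linear independence gives j ≤ r_j(r_j+1)/2. Together with j < N, this makes every exponent positive. ∎

Call a nonzero Y ∈ D a *cusp* if φ_Y has infinitely many minimizers.

**Lemma 4.3.** The cusps, together with 0, form a finite union of closed convex cones. If there is no cusp, the domain is properly finite-sided. If there is a cusp, some element of infinite order has an eigenvalue of modulus one.

*Proof.* For Y ∈ D, let Δ be the connected component of 1 in {φ_Y = φ_Y(1)}. Suppose Δ is finite. Then there is η > 0 such that φ_{Y′} > φ_{Y′}(1) + η on SΔ∖Δ for all Y′ ∈ C̄ near Y. By Lemma 4.1, the set {φ_{Y′} < φ_{Y′}(1) + η} lies in Δ.

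So Y is a cusp exactly when Δ is infinite. Compactness gives the second assertion.

Let E_m be the set of symmetric Y for which φ_Y is constant on some connected m-element set containing 1. Each E_m is a finite union of linear subspaces. The sequence decreases, so it stabilizes by Noetherianity. Intersecting with D gives the first assertion. Call the resulting cones Z_j.

If cusps exist, let Z₁ have maximal dimension and let Y₀ lie in its relative interior. For each minimizer γ of φ_{Y₀}, the nonnegative linear function φ_Y(γ) − φ_Y(1) vanishes on Z₁. So γ·Z₁ ⊂ ⋃Z_j, and γ maps span Z₁ onto some span Z_j, preserving trace.

It follows that infinitely many elements of Γ preserve span Z₁ and the trace on it. They form a subgroup, which contains an element of infinite order by Selberg's lemma. All its positive and negative powers are bounded on the image of Y₀. So it has an eigenvalue of modulus one. ∎

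## 5. Proof of Theorem C

Let L ⊂ ℙ^{n−1} be the unique minimal closed invariant set of the transposed group Γᵀ. Let L₀ ⊂ L consist of the attracting points of γᵀ, as γ ranges over the Γ-conjugates of the given element. The set L₀ is dense in L. If y is the point attached to γ, then γᵐ → 0 on the hyperplane y^⊥.

Let ν be a stationary probability measure on L for the uniform measure on Sᵀ. Then (sᵀ)_*ν ≤ |S|ν for s ∈ S. By Furstenberg's lemma, ν vanishes on proper projective subspaces [BQ, Lemma 4.6]. Put κ = 1/(2|S|).

For 0 < τ < 1, a *τ-neck* is a pair of linear forms p, q on ℝⁿ such that the two sets

$$A_1=\{|p|\le\tau|q|\},\qquad A_2=\{|q|\le\tau|p|\}$$

cover L and each has measure at least κ.

On a projective line, any two disjoint nondegenerate closed arcs have the form A₁, A₂ in suitable coordinates. The parameter τ is determined by the cross-ratio of their endpoints. It strictly decreases when an arc is shrunk.

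**Step 1.** *Let ℓ be the line through distinct y₁, y₂ ∈ L₀. Suppose L ∩ ℓ is covered by two disjoint arcs of parameter τ, containing y₁ and y₂ respectively. Then a τ-neck exists.*

Extend the coordinates p, q of ℓ to ℝⁿ, and put

$$u(h)=\nu\{y:|p(h^Ty)|<|q(h^Ty)|\}.$$

Then u(sh) ≤ |S|u(h) for s ∈ S. If γ₁ and γ₂ correspond to y₁ and y₂, then u(γ₁ᵐ) → 1 and u(γ₂ᵐ) → 0.

Both sequences γ_iᵐ tend to zero on E = y₁^⊥ ∩ y₂^⊥. By Lemma 4.1, γ₁ᵐ and γ₂ᵐ are joined by a path on which ‖h|_E‖ tends uniformly to zero as m → ∞. The first vertex h_m of this path with u ≤ 1/2 has u(h_m) ≥ κ.

Along a subsequence, h_mᵀ/‖h_m‖ converges to a nonzero map θ with image in E^⊥, the plane defining ℓ. It maps L∖ker θ into L ∩ ℓ. Since ker θ has measure zero, dominated convergence shows that (pθ,qθ) is a τ-neck.

**Step 2.** *No neck exists.*

Otherwise, let τ be the infimum of the parameters of necks, and take a limit (p,q) ≠ (0,0) of normalized necks whose parameters tend to τ. The closed sets A₁, A₂ still cover L and have measure at least κ. Since hyperplanes are null, τ > 0 and p, q are independent. So there is a neck of minimal parameter.

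Put L₁ = L ∩ {|p| < |q|} and L₂ = L ∩ {|q| < |p|}. Let ℓ be the line through points y_i ∈ L_i ∩ L₀. All four endpoints of the arcs A_i ∩ ℓ belong to L. Otherwise we could shrink an arc, and Step 1 would contradict minimality. By continuity, the same holds for all y₁ ∈ L₁ and y₂ ∈ L₂.

Choose nonzero w₁, w₂, w₃ ∈ ℝ² proportional to (τ,1), (−τ,1), (1,τ), with w₂ = w₁ + w₃. Consider the nonempty closed sets

$$M_i=\{v\in\mathbb R^n:(p(v),q(v))=w_i,\ [v]\in L\}.$$

The endpoint property gives M₁ + M₃ ⊂ M₂ and M₂ − M₃ ⊂ M₁. Thus M₁ is invariant under the closed additive group generated by M₃ − M₃.

The set M₃ is uncountable. Otherwise L₂ would lie on countably many lines through a point of L₁, and would have measure zero since n ≥ 3. An uncountable closed subgroup of ℝⁿ contains a line. Hence L contains a projective line.

By Zariski density, some Γᵀ-translate of this line misses {p = q = 0}. That translate lies in L but is not covered by A₁ ∪ A₂, a contradiction.

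**Step 3.** By Steps 1 and 2, any two points of L₀ are joined by a projective segment in L. Taking limits, the same holds for any two points of L.

Suppose L contains the projectivization of a nonempty open subset O of a proper subspace V. Choose [y] ∈ L with y ∉ V. For each v ∈ O, the points [v+ty] lie in L for all t ≥ 0 or for all t ≤ 0. Both conditions on v are closed, so one holds on a nonempty open subset of O. Thus L contains an open subset of ℙ(V+ℝy).

Starting from a point, induction shows that L has nonempty interior. Its boundary is then a proper closed invariant subset of L, hence empty. So L = ℙ^{n−1}.

Consequently, the semidefinite forms Y of rank n−1 with kernel in L₀ are dense in ∂C. They satisfy inf φ_Y = 0, so they do not belong to D. The interior of 𝒫 therefore misses ∂C, and 𝒫 ⊂ C̄. Lemma 4.2 finishes the proof. ∎

## 6. Proof of Theorem D

The uniform case is Selberg's.

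### Inner type implies finite-sided

The finiteness argument below is in the spirit of [Lo]. Put 𝒜 = ℚ𝒪, a central simple algebra. Call a subspace *rational* if it equals eℝⁿ for an idempotent e ∈ 𝒜.

If Y ∈ C̄ has image eℝⁿ, then φ_Y(γ) is a positive definite quadratic function of γe. The set 𝒪e is discrete, and Γ lies in finitely many left translates of 𝒪. So φ_Y takes only finitely many values below any given bound.

By reduction theory [Bo, §§13, 15], finitely many rational translates of a Siegel set meet every Γ-orbit. The forms in a Siegel set can be written as

$$h\cdot\sum_i a_iY_i^0=\sum_i(a_i-a_{i+1})\;h\cdot(Y_1^0+\dots+Y_i^0),$$

with a₁ ≥ … ≥ a_m > a_{m+1} = 0. Here the partial sums of the fixed forms Y_i⁰ have images forming a rational flag, and h lies in a compact subset of its stabilizer. The usual Siegel constant has been absorbed into h.

A compact set of semidefinite forms with a given image lies in the convex hull of finitely many such forms. So there are finitely many Y_j with rational images, spanning a cone 𝒬 with Γ·𝒬 ⊃ C.

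By Dickson's lemma, the set of tuples (φ_{Y_j}(γ))_j has finitely many minimal elements, and every tuple dominates one of them. Therefore 𝒬 is a finite union of polyhedral cones 𝒬_γ, on each of which a fixed γ minimizes φ_Y.

The cones γ·𝒬_γ and their translates under Γ ∩ SO(n) lie in D. They contain every point of D ∩ C lying on no bisector, so they cover D. Hence D is polyhedral, and the domain is finite-sided.

### Finite-sided and non-uniform implies inner type

By Lemma 4.2, D = 𝒫. Since Γ is not uniform, D has a nonzero face in ∂C. Choose such a face Φ of maximal dimension. Let Y₀ lie in its relative interior, and put V = im Y₀, E = span Φ and k = n − dim V.

Let Δ be the set of minimizers of φ_{Y₀}. For γ ∈ Δ, the intersection D ∩ γ⁻¹D is a face of both cones and contains Φ. So γΦ is a face of D. The stabilizer of Φ preserves the trace on Φ and permutes its extreme rays.

Let Γ₀ be any finite-index subgroup of the pointwise stabilizer of Φ. It follows that Δ is a finite union of cosets γ_iΓ₀.

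*Claim: a continuous function on C is bounded if it is invariant under scaling and under Γ₀, and depends only on Y modulo E.*

Given Y ∈ C, choose γ ∈ Δ minimizing φ_Y on Δ. For large t, the form γ·(Y+tY₀) satisfies the finitely many inequalities defining D. Thus

$$C\subset\Gamma_0\Big(\bigcup_i\gamma_i^{-1}D\Big)+E.$$

If Y′ ∈ γ_i⁻¹D∖Φ, then Y′+Y₀ is relatively interior to a face larger than Φ. By maximality, it lies in C. So modulo E, each γ_i⁻¹D becomes a closed cone whose nonzero points lie in the image of C. Its projectivization is compact, which proves the claim.

Write forms in blocks with respect to V ⊕ V^⊥:

$$Y=\begin{pmatrix}A&R\\R^T&Q\end{pmatrix}.$$

The group Γ₀ acts on V preserving Y₀, so det Q is invariant. Apply the claim to

$$\operatorname{dist}(A-RQ^{-1}R^T,\,E)\big/(\det Q)^{1/k},$$

using the norm on Sym²V defined by Y₀. Boundedness forces E = Sym²V. Hence Γ₀ acts on V by ±1, and we may assume it fixes V pointwise.

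Suppose Γ₀ fixes a nonzero covector λ = (λ₁,λ₂). The vector x = Rᵀλ₁ + Qλ₂ represents Yλ modulo V, so it depends equivariantly on Y. The claim shows that xᵀQ⁻¹x/(det Q)^{1/k} is bounded. This forces λ₁ = 0 and k = 1.

So either Γ₀ fixes no nonzero covector, or it fixes only a line of them and dim V = n−1 ≥ 2. In both cases, **its space of fixed vectors has larger dimension than its space of fixed covectors**.

By Margulis's arithmeticity theorem [Ma], Γ is commensurable with **H**(ℤ), for a ℚ-form **H** of SL_n with **H**(ℝ) = SL(n,ℝ). We may assume Γ₀ ⊂ **H**(ℚ).

If **H** were an outer form, a field automorphism of ℂ would carry the standard representation of **H**(ℚ) to one isomorphic to its dual. The two dimensions would then be equal. So **H** is inner. It is therefore the norm-one group of a central simple ℚ-algebra split by ℝ, and Γ is of inner type. ∎

## 7. Dimension three, and completeness

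*Proof of Corollary E.* A strongly irreducible discrete subgroup of SL(3,ℝ) is either Zariski dense or conjugate to a non-elementary subgroup of SO(2,1).

In the first case, (B2) provides a loxodromic element whose middle eigenvalue has modulus different from one. It or its inverse satisfies the hypothesis of Theorem C. A central simple ℚ-algebra of degree three is either M₃(ℚ) or a division algebra, and division algebras give uniform lattices. So Theorems C and D give the result.

In the second case, suppose the domain is finite-sided. Fix a point x₀ of the hyperbolic plane. The axis of a hyperbolic element is the Lorentz-orthogonal of a unit spacelike vector v. On a subset of Γ, the norm |γv| is bounded exactly when γ⁻¹x₀ stays at bounded distance from this axis.

The translates of the axis are locally finite, so |γv| attains its minimum. After translating v, we have vvᵀ ∈ D. This form is a cusp, because v has infinite stabilizer.

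There are infinitely many inequivalent axes. By Lemma 4.3, two of them give cusps vvᵀ and v′v′ᵀ whose sum is also a cusp. Then infinitely many points of Γx₀ lie within a bounded distance of both axes. This is impossible, since distinct axes in a discrete group have no common endpoint. ∎

Finally, Kapovich conjectured that the completeness hypothesis of Poincaré's theorem is automatic for Selberg polyhedra [Ka; Du1, §8]. Du [Du2] proved this for n = 3 and finite volume.

**Proposition F.** Let S ⊂ SL(n,ℝ) be finite and symmetric, and put

$$D_S=\{Y\in X:\operatorname{tr}(sYs^T)\ge\operatorname{tr}Y\ \text{ for all } s\in S\}.$$

Suppose each facet, lying in {tr(sYsᵀ) = tr Y}, is paired by s with a facet, and that the glued space is a manifold or orbifold. Then its path metric is complete.

*Proof.* The function log tr Y is proper and 1-Lipschitz on X. It takes equal values at paired points, by the equation of the facet. So it descends to a 1-Lipschitz function on the glued space. Its sublevel sets there are images of compact sets. Every Cauchy sequence lies in one of them, and therefore converges. ∎
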